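\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\vtimes}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{int}

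\begin{document}

\title{Unitary two-dimensional conformal field theories are local}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a unitary conformal field theory in the sense of Segal, which is only required to respect cuts along circles, also respects cuts of codimension two.
Every compact 1-manifold receives a von Neumann factor, and state spaces glue along intervals by Connes fusion.
The factors satisfy the split property, strong additivity, and Haag duality for all finite unions of intervals, and they have no nontrivial superselection sectors.
Neither rationality nor energy bounds are assumed.
The main step is to show that bordisms whose incoming and outgoing boundaries \emph{touch} act by bounded operators, which we do by exchanging the roles of space and time.
\end{abstract}

\tableofcontents

\section{Introduction}

A conformal field theory in the sense of Segal~\cite{SegalCFT} assigns a Hilbert space $H_Y$ to each closed 1-manifold~$Y$ and an operator to each 2-dimensional bordism.
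Its only locality axiom concerns cutting a surface along circles.
This paper shows that a unitary theory obeys a second cutting law, in which the circles themselves are cut into intervals.
The algebras needed to state this law are constructed from the theory.
Our hypotheses are Segal's axioms with unitarity and a unique vacuum, recalled in Definition~\ref{def:cft}.

\begin{thm}\label{thmA}
A unitary conformal field theory determines a von Neumann algebra $\A(I)$ for every compact oriented 1-manifold~$I$.
It acts faithfully and normally on $H_Y$ for every embedding $I\subset Y$, compatibly with inclusions and diffeomorphisms, and the following hold.
\begin{enumerate}
\item If $Y$ is cut along a finite set into $I$ and $K$, then $\A(I)$ and $\A(K)$ are factors, and each is the commutant of the other on~$H_Y$.
\item $\A(I\sqcup J)=\A(I)\vtimes\A(J)$.
\item If $I$ is cut along a finite set into $I_1$ and $I_2$, then $\A(I_1)$ and $\A(I_2)$ generate $\A(I)$.
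\item $\A(\bar J)\cong\A(J)^\op$, and if $I$, $J$ and $\bar K$ have the same collared boundary, there are canonical unitaries of bimodules
$$H_{J\cup\bar J}\cong L^2\A(J),\qquad H_{I\cup\bar J}\boxtimes_{\A(J)}H_{J\cup K}\cong H_{I\cup K}.$$
The latter are associative.
\end{enumerate}
\end{thm}

We also prove a descent statement, Theorem~\ref{thmC}: compatible representations of the algebras of all arcs of a circle glue to a multiple of the state space of that circle.
Theorem~\ref{thmD} extends this and parts (1)--(3) to theories whose left and right central charges differ.

The question answered by Theorem~\ref{thmA} comes from elliptic cohomology.
Segal~\cite{SegalEC} proposed conformal field theories as cocycles.
Stolz and Teichner~\cite{ST04,ST11} pointed out that a Mayer--Vietoris sequence requires cutting circles into intervals, and they added von Neumann algebras and Connes fusion to the definition for this purpose.
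The same concern shapes the bordism category of Berwick-Evans and Pavlov~\cite{BEP}, whose classification of 1-dimensional theories rests on descent.
In dimension one there are no cuts of codimension two.
In higher dimensions Grady and Pavlov~\cite{GPlocal} prove descent for theories that come with values in all codimensions.
This leaves open whether theories with infinite-dimensional state spaces have such values.
Theorem~\ref{thmA} says that for unitary conformal theories, the structure needed to cut a closed 1-manifold is a consequence of Segal's axioms.

Our starting point is the description in~\cite{BEP} of a bordism as the region between two cuts $Y_0\le Y_1$ of an ambient manifold, subject to cutting laws rather than gluing laws.
The inequality is not strict.
In a surface, two such cuts can agree along some arcs and enclose handles elsewhere.
Segal's axioms assign an operator $Z(Y_0,Y_1)$ only to disjoint cuts.

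\begin{thm}\label{thmB}
The operators of a unitary conformal field theory extend uniquely to bounded operators $Z(Y_0,Y_1)\colon H_{Y_0}\to H_{Y_1}$, defined for all cuts $Y_0\le Y_1$ of a Riemannian surface, such that
$$Z(Y_1,Y_2)\,Z(Y_0,Y_1)=Z(Y_0,Y_2)\qquad\text{whenever } Y_0\le Y_1\le Y_2.$$
\end{thm}

The algebra $\A(I)$ is generated by the operators of cuts that agree outside~$I$.
We deduce Theorem~\ref{thmA} from Theorem~\ref{thmB} by using touching bordisms that change the topology of the cut.

\subsection{Why is a state space hard to cut?}

An ordinary bordism has positive thickness everywhere and acts by a Hilbert--Schmidt operator.
To act on one interval and leave the rest of the circle alone, its thickness must go to zero on the rest of the circle.
It is easy to define the limit on a dense subspace, but the Hilbert--Schmidt norms diverge, and the axioms give no evident bound on the operator norms.
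Such a bound is essential, because unbounded operators that commute on a dense subspace need not generate commuting von Neumann algebras.
The same difficulty appears as the problem of strong locality for vertex operator algebras~\cite{CKLW}.

\subsection{Why exchange space and time?}

The norm of a Hilbert--Schmidt operator $T$ is the limit of $(\tr(T^*T)^n)^{1/2n}$.
When $T$ comes from a bordism, this trace is the partition function of a closed surface.
That surface can also be cut along curves running in the time direction, and the Cauchy--Schwarz inequality for these cuts separates the thick part of the bordism from its thin parts.
The thick part stays fixed in the limit.
Each thin part is conformally a long flat rectangle, whose contribution is computed exactly by the conformal anomaly.

This exchange of directions is Nelson's symmetry.
Guerra, Rosen and Simon~\cite{GRS} used it to bound Hamiltonians of $P(\phi)_2$ models uniformly in the volume.
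The quantity $\int(\delta')^2/\delta$ that controls a thin part of thickness $\delta$ also appears in the energy inequality of Fewster and Hollands~\cite{FH}.

\subsection{Related work}

The idea of obtaining local algebras from degenerate surfaces is due to Henriques~\cite{Hen}.
Tener~\cite{Tener} proved the required boundedness for the free fermion and theories derived from it.
Henriques and Tener treated degenerate annuli in representations of the Virasoro algebra~\cite{HTann}, and annuli with insertions when a conformal net is already given~\cite{HTvoa}.
Nets were constructed from vertex operator algebras under analytic hypotheses by Carpi, Kawahigashi, Longo and Weiner~\cite{CKLW}, and a recent preprint~\cite{OAI} does so for all unitary strongly rational vertex operator algebras.
Nonchiral examples are constructed in~\cite{AGT}.
Our input is a theory in all genera, and we assume nothing about its chiral algebra.

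In the language of nets~\cite{KLM,BDH}, parts (1)--(3) of Theorem~\ref{thmA} are Haag duality for unions of intervals, the split property, and strong additivity.
In particular, the $\mu$-index is one.
Rehren~\cite{Rehren} conjectured that modular invariance of a rational theory is equivalent to the absence of superselection sectors; see~\cite{BKL} for the completely rational case and~\cite{BCKLM} for a physical argument beyond it.
To our knowledge, Theorem~\ref{thmC} is the first derivation of the absence of sectors from the functorial axioms that does not assume rationality.

Our results have two limits.
First, we cut along the 0-manifolds that separate closed 1-manifolds, which are those that bound.
We assign nothing to a single point (see Remark~\ref{rmk:categories}), and we do not construct a target for the fully extended bordism categories of~\cite{GPbord}, a problem raised in~\cite{KP}.
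Second, we do not treat fermions, supersymmetry, or maps to a target manifold, all of which enter the Stolz--Teichner conjecture.

\subsection{Notation and terminology}

Manifolds are smooth and oriented, diffeomorphisms preserve orientation, and a bar reverses orientation.
An \emph{arc} in a circle is a closed connected proper subset with nonempty interior.
We write $\B(H)$ for the bounded operators on~$H$, a prime on an algebra for its commutant, and $\vtimes$ for the spatial tensor product.
Inner products are linear in the second variable.

\subsection{Structure of the paper}

Section~\ref{sec:cft} fixes the axioms.
Section~\ref{sec:touch} contains all the estimates and proves Theorem~\ref{thmB}.
Section~\ref{sec:local} constructs the local algebras, and Section~\ref{sec:main} proves the remaining theorems.
The facts we use about von Neumann algebras are collected in Section~\ref{sec:vn}.

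\section{Cuts and conformal field theories}\label{sec:cft}

\subsection{The definition of a unitary conformal field theory}

\begin{defn}
A \emph{cut} of a surface $M$ without boundary is a closed subset of~$M$, called the \emph{past}, which is a subsurface with compact smooth boundary~$Y$.
We denote the cut by~$Y$, and call the closure of the complement of the past its \emph{future}.
Write $[Y_0,Y_1]$ for the intersection of the future of $Y_0$ with the past of~$Y_1$.
We say that $Y_0\le Y_1$ if the past of $Y_0$ is contained in that of $Y_1$ and $[Y_0,Y_1]$ is compact.
We say that $Y_0<Y_1$ if in addition $Y_0\cap Y_1=\emptyset$.
\end{defn}

If $Y_0<Y_1$, then $[Y_0,Y_1]$ is a \emph{bordism} from $Y_0$ to~$Y_1$, that is, a compact surface with boundary $\bar Y_0\sqcup Y_1$.
A general pair $Y_0\le Y_1$ will be called a \emph{touching bordism}.

For a compact Riemannian surface $(W,g)$ and a real function $\sigma$ on it, set
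$$S(g,\sigma)=\int_W\bigl(|d\sigma|^2+R\,\sigma\bigr)\,dA+2\int_{\partial W}k\,\sigma\,ds,$$
where $R$ is the scalar curvature and $k$ is the geodesic curvature.

\begin{defn}\label{def:cft}
A \emph{unitary conformal field theory} of central charge $c\in\R$ consists of a Hilbert space $H_Y$ for each closed 1-manifold $Y$ and a vector $Z(W)=Z(W,g)\in H_{\partial W}$ for each compact Riemannian surface, subject to the following axioms.
\begin{enumerate}
\item[(Z1)] The assignment $Y\mapsto H_Y$ is a symmetric monoidal functor that sends diffeomorphisms $\phi$ to unitaries $U(\phi)$ and is compatible with the involutions, $H_{\bar Y}=\overline{H_Y}$.
\item[(Z2)] The vectors $Z(W)$ are natural for isometries, multiplicative for disjoint unions, and satisfy $Z(\bar W)=\overline{Z(W)}$.
\item[(Z3)] For $Y_0<Y_1$, regard $Z([Y_0,Y_1])$ as a Hilbert--Schmidt operator $Z(Y_0,Y_1)\colon H_{Y_0}\to H_{Y_1}$. Then $Z(Y_1,Y_2)Z(Y_0,Y_1)=Z(Y_0,Y_2)$ whenever $Y_0<Y_1<Y_2$.
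\item[(Z4)] $Z(W,e^{2\sigma}g)=\exp\bigl(\frac{c}{24\pi}S(g,\sigma)\bigr)Z(W,g)$.
\item[(Z5)] For a smooth family of metrics $g_s$, $s\in[0,1]$, the vector $Z(W,g_s)$ is weakly continuous in~$s$.
\item[(Z6)] On $H=H_{S^1}$, the flat cylinder of circumference $2\pi$ and height $t$ acts by $e^{-t(\Delta-c/12)}$, where $\Delta\ge0$ is self-adjoint. The kernel of $\Delta$ is one-dimensional and is spanned by the vector of the unit disk.
\end{enumerate}
We write $\Omega\in H$ for the unit vector that is a positive multiple of the vector of the disk.
\end{defn}

These are Segal's axioms for a unitary theory with a unique vacuum and equal left and right central charges.
The metric serves to trivialize the determinant line, and $\Delta$ is the operator $L_0+\bar L_0$.
Any boundary circle can be regarded as incoming or outgoing, so (Z3) applies whenever a surface is cut into two parts along interior circles.
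We fix such a theory until Section~\ref{sec:anomaly}.

\begin{rmk}\label{rmk:lip}
The functional $S(g,\tau)$ is defined for Lipschitz functions~$\tau$.
It is additive under cutting, and $S(g,\sigma+\tau)=S(g,\sigma)+S(e^{2\sigma}g,\tau)$ for smooth~$\sigma$.
Hence (Z4) defines $Z$ unambiguously on metrics $e^{2\tau}g$ with $g$ smooth and $\tau$ Lipschitz, and (Z2) and (Z3) remain true.
We need this for doubles: if $W$ is glued to $\bar W$ along boundary circles by Schwarz reflection, then the doubled metric has this form.
\end{rmk}

\subsection{Annuli}

\begin{lem}\label{lem:annuli}
\leavevmode
\begin{enumerate}
\item An annulus with one incoming and one outgoing circle acts injectively and with dense range. So does a disjoint union of such annuli.
\item If $\phi_t$ is the flow of a vector field on~$Y$, then $U(\phi_t)$ is strongly continuous.
\item M\"obius transformations of $S^1$ fix~$\Omega$. If $\phi_t$ is a M\"obius flow with two fixed points on~$S^1$, then $U(\phi_t)\to|\Omega\rangle\langle\Omega|$ weakly as $t\to\infty$.
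\end{enumerate}
\end{lem}

\begin{proof}
An annulus is conformally diffeomorphic to a flat cylinder.
Its operator is therefore a positive multiple of $U(\alpha)e^{-m\Delta}U(\beta)$ for some $m>0$ and diffeomorphisms $\alpha$,~$\beta$, which gives~(1).

For~(2), let $A$ be a union of annuli ending at~$Y$, and extend $\phi_t$ to a flow on $A$ that is stationary near the incoming boundary.
By (Z2) and~(Z5), $U(\phi_t)Z(A)$ is weakly continuous.
So $U(\phi_t)$ is weakly continuous by~(1), and hence strongly continuous.

A M\"obius transformation extends conformally to the disk.
It thus multiplies $\Omega$ by a positive number, which is $1$ by unitarity.
Up to a positive factor, $e^{-\Delta}U(\phi_t)e^{-\Delta}$ is the operator of the annulus
$$\{|z|\le e\}\setminus\phi_t\bigl(\{|z|<e^{-1}\}\bigr).$$
Its boundary circles are round and are parametrized by M\"obius maps, and the inner one shrinks to a point of $S^1$ as $t\to\infty$.
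Hence
$$e^{-\Delta}U(\phi_t)e^{-\Delta}=\kappa_t\,U(\alpha_t)e^{-m_t\Delta}U(\beta_t)$$
with $\alpha_t$, $\beta_t$ M\"obius and $m_t\to\infty$.
Evaluating on $\Omega$ gives $\kappa_t=1$.
Since $e^{-\Delta}$ is compact, the right side tends to $|\Omega\rangle\langle\Omega|$ in norm.
This proves~(3), because $e^{-\Delta}$ has dense range.
\end{proof}

\section{Bordisms whose cuts touch}\label{sec:touch}

In this section we prove Theorem~\ref{thmB}.
We push the two cuts apart and bound the operator norms of the resulting bordisms uniformly.

\subsection{The doubling inequality}

A \emph{seam} in a Riemannian bordism $W$ is a properly embedded smooth interval from the incoming to the outgoing boundary.
We require that near each endpoint it be the imaginary axis in some holomorphic chart with values in the closed upper half-plane.
Suppose that finitely many disjoint seams divide $W$ into two parts $C$ and~$Q$, not necessarily connected, so that each seam has $C$ on one side and $Q$ on the other.
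Let $DC$ be obtained by gluing $C$ to $\bar C$ along the seams, by Schwarz reflection.
It is a bordism from the double of the incoming boundary of $C$ to the double of its outgoing boundary, with a metric as in Remark~\ref{rmk:lip}.
Define $DQ$ in the same way.

\begin{prop}\label{prop:doubling}
The operator norms satisfy $\|Z(W)\|^2\le\|Z(DC)\|\,\|Z(DQ)\|$.
\end{prop}

\begin{proof}
For a bordism $X$, let $X_n$ be the closed surface made of $2n$ copies of $X$ in a cycle, each being the reflection of the previous one, alternately in the outgoing and in the incoming boundary.
By (Z2) and~(Z3),
$$Z(X_n)=\tr\bigl(Z(X)^*Z(X)\bigr)^n,\qquad\text{so}\qquad \lim_{n\to\infty}Z(X_n)^{1/2n}=\|Z(X)\|.$$
In $W_n$, the $2n$ copies of a seam form a smooth closed curve.
These curves cut $W_n$ into two surfaces $C_n$ and~$Q_n$, made of the copies of $C$ and of~$Q$.
Thus $Z(W_n)$ is the pairing of the vectors $Z(C_n)$ and~$Z(Q_n)$.

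The squared norm of the vector $Z(C_n)$ is the value of $Z$ on the double of~$C_n$.
Every corner of $C$ is a standard quadrant in a holomorphic chart, so the reflections in its two sides commute.
The double of $C_n$ is therefore $(DC)_n$, and likewise for~$Q$.
The Cauchy--Schwarz inequality now reads
$$Z(W_n)^2\le Z((DC)_n)\,Z((DQ)_n).$$
Take $2n$-th roots and let $n\to\infty$.
\end{proof}

\subsection{The thin parts}

Let $Y_0\le Y_1$ be cuts of a Riemannian surface that have no component in common.
Identify a collar of $Y_0$ in its future conformally with a union of flat cylinders.
This gives coordinates $x+iy$, smooth up to $Y_0=\{y=0\}$, in which the metric is $e^{2u}(dx^2+dy^2)$.

The two cuts are tangent at each point of $Y_0\cap Y_1$.
We can therefore choose finitely many disjoint arcs of~$Y_0$, with $Y_0\cap Y_1$ in their interiors, such that over a neighborhood of these arcs the part of $[Y_0,Y_1]$ adjacent to $Y_0$ is
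$$\{0\le y\le\delta(x)\}$$
for a smooth function $\delta\ge0$.
This function is positive at the endpoints of the arcs.
Close to each endpoint choose a seam from $y=0$ to $y=\delta(x)$ that is a graph over the $y$-axis.
Choose a smooth function $\beta(x)\ge0$ that is positive on $Y_0\cap Y_1$ and is supported strictly between the two seams of each arc.

For small $s\ge0$, let $Y_1^s$ be the cut obtained from $Y_1$ by replacing $\delta$ with $\delta_s=\delta+s\beta$.
Then $Y_0<Y_1^s$ for $s>0$.

\begin{prop}\label{prop:uniform}
The operator norms $\|Z(Y_0,Y_1^s)\|$ remain bounded as $s\to0^+$.
\end{prop}

\begin{proof}
The seams divide $[Y_0,Y_1^s]$ into finitely many quadrilaterals and a part $C$ that does not depend on~$s$.
By Proposition~\ref{prop:doubling}, it suffices to bound $\|Z(DQ_s)\|$ for each of the quadrilaterals~$Q_s$.

Let $F\colon[0,\ell]\times[0,1]\to Q_s\subset\C$ be the conformal map that takes the vertical sides to the seams and the bottom side into~$Y_0$.
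Both $F$ and $\ell$ depend on~$s$.
The sides of $Q_s$ are smooth and its corners are standard quadrants in boundary charts, so $F$ is a diffeomorphism up to the boundary.
The metric pulls back to $e^{2\sigma}|dz|^2$ with $\sigma=u\circ F+\log|F'|$.
Thus $DQ_s$ is a rescaling of the flat cylinder of circumference $2\ell$ and height~$1$, and (Z4) and (Z6) give
\begin{equation}\label{eq:rect}
\|Z(DQ_s)\|=\exp\Bigl(\frac{c}{12\pi}\int_{[0,\ell]\times[0,1]}|d\sigma|^2+\frac{\pi c}{12\,\ell}\Bigr).
\end{equation}
We bound the two terms in the exponent.

The number $\ell$ is the extremal length of the family of curves joining the two seams.
It is at least the square of the Euclidean distance between the seams divided by the Euclidean area of~$Q_s$.
So $\ell$ is bounded away from zero.

The Dirichlet integral is conformally invariant, so that of $u\circ F$ is bounded.
By the Cauchy--Riemann equations, the Dirichlet integral of $\log|F'|$ equals that of the harmonic function $\alpha_s=(\arg F')\circ F^{-1}$ on~$Q_s$.
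The boundary values of $\alpha_s$ are given by the directions of the sides.
They are $0$ on the bottom, $\theta_s=\arctan\delta_s'$ on the top, and independent of $s$ on the seams.
Fix a small $s_0>0$ and a cutoff function $\chi(x)$ that equals $1$ near the support of $\beta$ and vanishes near the seams.
The function
$$\chi\,\frac{y\,\theta_s}{\delta_s}+(1-\chi)\,\alpha_{s_0}$$
has the same boundary values as~$\alpha_s$.
By the Dirichlet principle it is enough to bound its Dirichlet integral.
The second summand does not depend on~$s$, and the function $f=y\theta_s/\delta_s$ satisfies $|f|\le\pi/2$ and
$$|\partial_xf|\le|\delta_s''|+\frac{(\delta_s')^2}{\delta_s},\qquad
\int_0^{\delta_s}|\partial_yf|^2\,dy\le\frac{(\delta_s')^2}{\delta_s}.$$
By Taylor's formula, a nonnegative smooth function $h$ on $\R$ satisfies $(h')^2\le2h\sup|h''|$.
Apply this to $\delta_s$, extended to $\R$ with a fixed cutoff.
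It shows that $(\delta_s')^2/\delta_s$ is bounded uniformly in~$s$, and so \eqref{eq:rect} is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Given $Y_0\le Y_1$, choose $Y_-<Y_0$ and $Y_+>Y_1$ such that $[Y_-,Y_0]$ and $[Y_1,Y_+]$ are collars.
We claim that there is a bounded operator $T$ with
\begin{equation}\label{eq:past}
T\,Z(Y_-,Y_0)=Z(Y_-,Y_1).
\end{equation}
A common component of $Y_0$ and $Y_1$ contributes an identity tensor factor, so assume that there is none.
By Proposition~\ref{prop:uniform} there is a constant $L$ such that
$$\|Z(Y_-,Y_1^s)\xi\|\le L\,\|Z(Y_-,Y_0)\xi\|$$
for all $\xi$ and all small $s>0$.
The bordisms $[Y_-,Y_1^s]$ form a smooth family up to $s=0$.
By (Z5) and weak lower semicontinuity of the norm, the inequality also holds at $s=0$.
Since $Z(Y_-,Y_0)$ has dense range, $T$ exists and is unique.
This also proves the uniqueness in the theorem.

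Compose \eqref{eq:past} with $Z(Y_1,Y_+)$ and use (Z3) and the density of the range of $Z(Y_-,Y_0)$ again.
We obtain
\begin{equation}\label{eq:future}
Z(Y_1,Y_+)\,T=Z(Y_0,Y_+).
\end{equation}
As $Z(Y_1,Y_+)$ is injective, \eqref{eq:future} also characterizes~$T$, and it implies \eqref{eq:past} for \emph{every} cut $Y_-<Y_0$.
Set $Z(Y_0,Y_1)=T$.
For $Y_0\le Y_1\le Y_2$ we then have
$$Z(Y_1,Y_2)Z(Y_0,Y_1)Z(Y_-,Y_0)=Z(Y_1,Y_2)Z(Y_-,Y_1)=Z(Y_-,Y_2),$$
which is the equation that defines $Z(Y_0,Y_2)$.
\end{proof}

The characterizations \eqref{eq:past} and \eqref{eq:future} show that $Z(Y,Y)=\id$, and that the extended operators are natural for isometries, multiplicative, and conjugated by reversing the orientation.
Reversing the orientation and exchanging past and future gives the adjoint.
By \eqref{eq:future}, the operator $Z(Y_0,Y_1)$ depends only on a neighborhood of $[Y_0,Y_1]$ in the future of~$Y_0$.

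\subsection{Changing the ambient surface}

\begin{lem}\label{lem:glue}
Let $Y_0\le Y_1$ be cuts of~$M$, and let $(X,g)$ be a Riemannian bordism whose outgoing boundary is identified with~$Y_0$.
There is a smooth function $\sigma$ on $X$ such that $(X,e^{2\sigma}g)$ and the future of $Y_0$ glue to a smooth Riemannian surface, and then
$$Z(Y_0,Y_1)\,Z(X,e^{2\sigma}g)=Z(X\cup[Y_0,Y_1]).$$
If the metrics already glue smoothly outside a compact subset of~$Y_0$, then $\sigma$ can be supported in any neighborhood of that subset.
\end{lem}

\begin{proof}
In holomorphic boundary charts on the two sides, the identification is a diffeomorphism $h$ between real intervals.
It has a unique formal holomorphic extension, $\sum_kh^{(k)}(x)(iy)^k/k!$.
By uniqueness these extensions agree on overlaps, and by Borel's lemma they define a smooth structure on the union.
The two conformal structures then agree to infinite order along~$Y_0$, so the two metrics differ by a formal conformal factor.
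This factor is $1$ where the metrics already glue smoothly.
Another application of Borel's lemma gives~$\sigma$.
The formula is the cutting law in the glued surface, where $Z(Y_0,Y_1)$ is unchanged because the future of $Y_0$ is unchanged.
\end{proof}

\begin{lem}\label{lem:thin}
Let $O\subset M$ be an open set in which the pasts of $Y_0\le Y_1$ coincide.
Two metrics $g$ and $g'$ that agree near $[Y_0,Y_1]\setminus O$ give the same operator $Z(Y_0,Y_1)$.
\end{lem}

\begin{proof}
Let $T'$ be the operator for~$g'$.
Apply Lemma~\ref{lem:glue} to $(M,g')$ and a collar $X=[Y_-,Y_0]$ with the metric~$g$, choosing $\sigma$ supported in~$O$.
Inside $O$ the surfaces $X$ and $[Y_-,Y_1]$ coincide, so
$$T'\,Z(X,e^{2\sigma}g)=Z([Y_-,Y_1],e^{2\sigma}g).$$
Removing $\sigma$ by (Z4) changes both sides by the same factor.
Hence $T'$ satisfies \eqref{eq:past} for the metric~$g$.
\end{proof}

\section{Local operators}\label{sec:local}

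\subsection{The definition of the local algebras}

Let $P$ be a closed 0-manifold.
A \emph{$P$-curve} is a compact 1-manifold with boundary $P$ and a germ of a collar.
It may have closed components.
A $P$-curve $I$ and a $\bar P$-curve $K$ glue to a closed 1-manifold $I\cup K$.

\begin{defn}
A \emph{local bordism} $w\colon I\to I'$ between $P$-curves is a Riemannian surface with boundary $P\times(-\epsilon,\epsilon)$, together with two cuts $Y_0\le Y_1$ ending on that boundary and identifications
$$Y_0\cong I\sqcup S_0,\qquad Y_1\cong I'\sqcup S_1,$$
where $S_0$ and $S_1$ are closed.
Near the boundary, we require that the surface be the flat product $P\times(-\epsilon,0]\times(-\epsilon,\epsilon)$, that both pasts be its lower half, and that both identifications be given by the collars.
\end{defn}

For a $\bar P$-curve $K$, gluing a strip $K\times(-\epsilon,\epsilon)$ to $w$ gives a touching bordism, and hence an operator
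$$w_K\colon H_{I\cup K}\otimes H_{S_0}\to H_{I'\cup K}\otimes H_{S_1}.$$
By Lemma~\ref{lem:thin}, it does not depend on the metric of the strip.
Conversely, suppose that a touching bordism from $(I\cup K)\sqcup S_0$ to $(I'\cup K)\sqcup S_1$ is \emph{trivial near~$K$}, meaning that the two embeddings in the ambient surface agree on a neighborhood of~$K$.
Lemma~\ref{lem:thin} lets us make the metric flat near~$P$, so its operator has the form~$w_K$.

Call a vector \emph{regular} if it lies in the range of the operator of a union of annuli.
Regular vectors are dense by Lemma~\ref{lem:annuli}, and $\Omega$ is regular.

\begin{defn}
A \emph{local operator} $I\to I'$ is obtained by contracting $w_K$ with regular vectors in $H_{S_0}$ and~$H_{S_1}$.
It acts as a bounded map $H_{I\cup K}\to H_{I'\cup K}$ for every~$K$.
A \emph{monomial} is a composite of local operators.
Let $\cC_K(I,I')$ be the ultraweakly closed span of the monomials $I\to I'$ acting on $H_{I\cup K}$, and set $\A_K(I)=\cC_K(I,I)$.
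\end{defn}

Adjoints of local operators are local, so $\A_K(I)$ is a von Neumann algebra.
When $Y=I\cup K$ is understood we write it as $\A(I)\subset\B(H_Y)$.
The description in terms of bordisms that are trivial near $K$ shows that it does not depend on the collars, that it increases with $I\subset Y$, and that $U(\phi)\A(I)U(\phi)^*=\A(\phi(I))$.

\begin{ex}\label{ex:cusp}
Remove open collars from $P$-curves $I$ and~$I'$, reverse the first, and join the two remainders into a closed curve.
Let $F$ be a compact surface bounded by this curve and possibly by further circles, each declared incoming or outgoing.
Give $F$ a cusp at each junction, modeled on $\{0\le y\le\delta(x)\}$ for a smooth $\delta\ge0$ that vanishes exactly for $x\ge0$.
Continue both cuts along the positive $x$-axis, thicken slightly, and choose a metric.
The result is a local bordism $I\to I'$, and we call $F$ its \emph{thick part}.
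\end{ex}

\begin{lem}\label{lem:commute}
Local operators $I\to I'$ commute with local operators $K\to K'$.
In particular, $\A(I)$ and $\A(K)$ commute on $H_{I\cup K}$.
\end{lem}

\begin{proof}
Glue the two local bordisms along their boundaries.
Between the incoming and outgoing cuts of the result lie two intermediate cuts, each following the incoming cut on one side and the outgoing cut on the other.
By Theorem~\ref{thmB} and Lemma~\ref{lem:thin}, cutting along these expresses one operator as the composite in either order.
\end{proof}

The next lemma says that inserting a monomial changes a surface only near~$I$.

\begin{lem}\label{lem:insert}
Let a Riemannian bordism $X$ be cut along $I\cup K$ into bordisms $X_-$ and~$X_+$.
Let $D\subset\Int X$ be a compact subsurface whose interior contains $I\setminus P$, and let $x\colon I\to I$ be a monomial.
Then $Z(X_+)\,x\,Z(X_-)$ is the contraction of $Z(X\setminus\Int D)$ with a vector $v_x\in H_{\partial D}$, constructed from $x$ by operations inside $\Int D$.
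\end{lem}

\begin{proof}
By Lemma~\ref{lem:thin}, we may give the touching bordism of each factor of $x$ the metric of $X$ near~$K$.
The vector inserted in the extra incoming circles of the first factor is regular.
Adjoin the corresponding annuli to~$X_-$, and attach the first factor by Lemma~\ref{lem:glue}, with a rescaling that vanishes on $X_-\setminus\Int D$.
The result is again an ordinary bordism.
Attach the other factors in the same way, and finally attach~$X_+$.
We obtain $X$ with $D$ replaced by a surface $D_x$, whose boundary consists of $\partial D$ and extra circles carrying vectors.
Let $v_x$ be the contraction of $Z(D_x)$ with those vectors, divided by the anomaly factors of the rescalings.
\end{proof}

\subsection{The complement of a point}

\begin{prop}\label{prop:point}
For $p\in S^1$, the algebras of the arcs that avoid $p$ generate $\B(H)$.
\end{prop}

\begin{proof}
Choose disjoint arcs $J$ and $J'$, with interior points $p\in J$ and $p'\in J'$.
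Let $\phi_t$ be a M\"obius flow that fixes these two points and contracts toward~$p'$, and write $U_t=U(\phi_t)$.

Fix a local bordism $J'\to J'$ whose thick part is an annulus with one extra incoming circle, and let $b\in\A(J')$ range over its local operators.
Attaching this bordism to a disk gives an annulus.
By Lemmas \ref{lem:glue} and~\ref{lem:annuli}, the vectors $b\Omega$ are dense in~$H$.

Next, reconnect the two arcs complementary to $J\cup J'$ so that $J'$ and $J$ lie on different circles, using a local bordism whose thick part is a disk with four cusps.
Identify each new circle with $S^1$ by a diffeomorphism that is the identity near~$J'$, respectively near~$J$.
We obtain a bounded operator $s\colon H\to H\otimes H$, with $J'$ in the first factor.
The operator
$$u=(\langle\Omega|\otimes1)\,s$$
is a local operator for the arc complementary to~$J$.
The vector $s\Omega$ is a nonzero multiple of the vector of an annulus, so $u\Omega\ne0$ by Lemma~\ref{lem:annuli}(1).

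For $t\ge0$, the operator $b_t=U_tbU_t^*$ is local in~$J'$, so $sb_t=(b_t\otimes1)s$ by Lemma~\ref{lem:commute}.
Therefore
$$uU_t\,b\Omega=u\,b_t\Omega=(\langle U_tb^*\Omega|\otimes1)\,s\Omega.$$
Contraction with a fixed vector of $H\otimes H$ is a compact operator.
By Lemma~\ref{lem:annuli}(3), the right side thus converges in norm to $\langle\Omega,b\Omega\rangle\,u\Omega$.
Hence $uU_t\to|u\Omega\rangle\langle\Omega|$ strongly, and
$$U_t^*u^*u\,U_t\longrightarrow\|u\Omega\|^2\,|\Omega\rangle\langle\Omega|\qquad\text{weakly}.$$
Each operator on the left belongs to the algebra of an arc that avoids~$p$.
So the algebra in question contains $|\Omega\rangle\langle\Omega|$.
It also has $\Omega$ as a cyclic vector, so it is $\B(H)$.
\end{proof}

\subsection{A Reeh--Schlieder theorem for surfaces}

\begin{prop}\label{prop:rs}
If $W$ is a connected Riemannian bordism from a circle to~$Y$, then $Z(W)$ has dense range in~$H_Y$.
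\end{prop}

\begin{proof}
We use induction on the genus of $W$ plus the number of components of~$Y$.
For a disk the claim is that $\Omega\ne0$, and for an annulus it is Lemma~\ref{lem:annuli}.

In general, let $\eta$ be orthogonal to the range, and let $\hat W$ be obtained by filling the incoming circle with a disk.
For a closed disk $D\subset\Int\hat W$, consider the closure of the range of $Z(\hat W\setminus\Int D)\colon H_{\partial D}\to H_Y$.
By Lemma~\ref{lem:annuli}, it does not change if $D$ is replaced by a disk in its interior.
Since $\hat W$ is connected, it is independent of~$D$.
So $\eta$ is orthogonal to it for every~$D$.

Let $\Gamma\subset\Int\hat W$ be a simple closed curve, with collars $X_-$ and $X_+$ on its two sides.
For $x\in\B(H_\Gamma)$, let $Z(\hat W;x)\in H_Y$ be obtained from $Z(\hat W)$ by replacing $Z(X_+)Z(X_-)$ with $Z(X_+)xZ(X_-)$.
The functional $x\mapsto\langle\eta,Z(\hat W;x)\rangle$ is normal.
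An arc of $\Gamma$ has a disk neighborhood, so by Lemma~\ref{lem:insert} the functional vanishes on the monomials of every arc.
By Proposition~\ref{prop:point} it vanishes identically.
Taking $x$ of rank one, we find that $\eta$ is orthogonal to the vector of $\hat W$ cut open along~$\Gamma$, with arbitrary vectors inserted in the two new circles.

If the genus is positive, choose $\Gamma$ nonseparating and fill one of the new circles with a disk.
This gives a connected bordism of smaller genus, so $\eta=0$ by induction.
If the genus is zero, then $Y$ has at least two components, and we choose $\Gamma$ parallel to one of them.
Then $\eta$ is orthogonal to the range of $Z(W_1)\otimes Z(W_2)$, where $W_1$ and $W_2$ are the two pieces.
Both factors have dense range by induction, so again $\eta=0$.
\end{proof}

\begin{cor}\label{cor:dense}
For any $\bar P$-curves $K$ and $K'$ there is a local bordism $K\to K'$ with the following property.
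For every $P$-curve~$I$, its local operators $H_{I\cup K}\to H_{I\cup K'}$ have ranges that span a dense subspace, and kernels that intersect in zero.
\end{cor}

\begin{proof}
In Example~\ref{ex:cusp}, take a connected thick part with one extra circle.
If $P=\emptyset$, then $H_I$ is a tensor factor on which nothing acts, and we may assume $I=\emptyset$.
Apply the local operators to the vector of a connected surface with boundary $I\cup K$, taken to be empty if $I\cup K$ is.
By Lemma~\ref{lem:glue}, the resulting vectors are dense in the range of a connected bordism from the extra circle to $I\cup K'$.
Proposition~\ref{prop:rs} gives the claim about ranges.
The same argument applies to the adjoints and gives the claim about kernels.
\end{proof}

\begin{cor}\label{cor:transport}
There are unique ultraweakly continuous linear isomorphisms $\cC_K(I,I')\cong\cC_{K'}(I,I')$ that match the two actions of each monomial.
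They preserve composition and adjoints.
\end{cor}

\begin{proof}
Let $\cC(I,I')\subset\cC_K(I,I')\oplus\cC_{K'}(I,I')$ be the ultraweakly closed span of the pairs of actions of monomials.
By Lemma~\ref{lem:commute}, each of its elements $(x,x')$ satisfies $x'v=vx$ for all local operators $v\colon K\to K'$.
By Corollary~\ref{cor:dense}, $x=0$ if and only if $x'=0$.
The four spaces $\cC(I_1,I_2)$ with $I_1,I_2\in\{I,I'\}$ form a von Neumann algebra of $2\times2$ matrices.
Its two projections are thus injective normal homomorphisms, and they are surjective by~(V1).
\end{proof}

From now on we omit the subscript, and write $x_K$ for the action of $x\in\cC(I,I')$ on $H_{I\cup K}$ when needed.
Thus $\A(I)$ depends only on~$I$, and acts faithfully and normally on $H_Y$ for every $Y\supset I$.
These actions are compatible with inclusions and diffeomorphisms, because this is true for monomials.

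\section{Duality, fusion, and descent}\label{sec:main}

\subsection{Duality}

The proof of duality uses a bordism that exchanges two copies of $I$ and leaves two copies of its complement in place.
Local implementations of such an exchange appear in the work of D'Antoni and Longo~\cite{DL}, and the underlying branched surfaces appear in the replica method~\cite{CC}.
Theorem~\ref{thmB} turns those surfaces into bounded operators.

\begin{prop}\label{prop:duality}
If $Y=I\cup K$, then $\A(K)'=\A(I)$ on~$H_Y$.
\end{prop}

\begin{proof}
One inclusion is Lemma~\ref{lem:commute}.
Let $y\in\A(K)'$.
Let $N\subset K$ be a closed collar of~$\partial K$, let $I^+=I\cup N$, and let $K^-$ be the closure of $K\setminus N$.
We first show that $y\in\A(I^+)$.

Cut the two copies of $N$ out of $Y\sqcup Y$, and glue them back with their ends on the side of $I$ exchanged.
The result is again diffeomorphic to $Y\sqcup Y$, by a diffeomorphism that preserves each copy of $K^-$ and exchanges the copies of~$I$.
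Corollary~\ref{cor:dense}, applied to this regluing, gives a family of operators
$$s\colon H_Y\otimes H_Y\to H_Y\otimes H_Y$$
whose ranges span a dense subspace.

The underlying touching bordism is trivial near the second copy of~$K^-$.
If we regard the first incoming and first outgoing copies of $Y$ as extra circles and contract them with regular vectors, we therefore get an element of $\A(I^+)$.
Hence
$$s\,(1\otimes z)=(1\otimes z)\,s\qquad\text{for }z\in\A(I^+)'.$$
The bordism also carries a neighborhood of the first incoming copy of $I$ identically to a neighborhood of the second outgoing copy.
So contracting the second incoming and first outgoing copies of $Y$ gives an element of $\A(K)$.
Hence
$$s\,(y\otimes1)=(1\otimes y)\,s.$$
Together these give $(1\otimes yz)s=s(y\otimes z)=(1\otimes zy)s$.
Since the ranges of the operators $s$ span a dense subspace, $yz=zy$.
Thus $y\in\A(I^+)''=\A(I^+)$.

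Now let $\phi_t$ be the flow of a vector field on $Y$ that points into $I$ along $\partial I$.
For each $t>0$ we have $\phi_t(I^+)\subset I$ if $N$ is small enough.
So $U(\phi_t)yU(\phi_t)^*\in\A(I)$.
Letting $t\to0$ and using Lemma~\ref{lem:annuli}(2) gives $y\in\A(I)$.
\end{proof}

Since $\A(\emptyset)=\C$, it follows that $\A(Y)=\B(H_Y)$ for closed~$Y$.

\begin{cor}\label{cor:split}
The commuting subalgebras $\A(I)$ and $\A(J)$ identify $\A(I\sqcup J)$ with $\A(I)\vtimes\A(J)$.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:transport}, we may compute on $H_{I\cup\bar I}\otimes H_{J\cup\bar J}$.
There
$$\A(I)\vtimes\A(J)\subset\A(I\sqcup J)\subset\bigl(\A(\bar I)\vtimes\A(\bar J)\bigr)',$$
and the outer terms agree by Proposition~\ref{prop:duality} and~(V2).
\end{proof}

\begin{cor}\label{cor:additive}
If $I$ is cut along a finite set $E$ into $I_1$ and~$I_2$, then $\A(I_1)$ and $\A(I_2)$ generate $\A(I)$.
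\end{cor}

\begin{proof}
Work on $H_{I\cup K}$, and let $y$ commute with $\A(I_1)$ and $\A(I_2)$.
By Proposition~\ref{prop:duality}, it suffices to show that $y\in\A(K)$.
Let $N\subset\Int I$ be a union of small disjoint closed intervals around the points of~$E$.
By Corollary~\ref{cor:split}, $y$ commutes with $\A(I\setminus\Int N)$, so $y\in\A(K\sqcup N)$.
This holds for every such~$N$.

Fix one of them, and embed each of its components in a separate circle.
This represents $\A(K\sqcup N)=\A(K)\vtimes\A(N)$ faithfully on $H_{I\cup K}\otimes H^{\otimes E}$.
Because $y$ lies in the corresponding algebra for every smaller neighborhood, it commutes with the algebra of every arc of these circles that avoids~$E$.
By Proposition~\ref{prop:point}, it commutes with $1\otimes\B(H^{\otimes E})$.
Hence $y\in\A(K)\otimes1$.
\end{proof}

\begin{cor}\label{cor:hom}
For $P$-curves $I$, $J$ and a $\bar P$-curve~$K$, we have $\cC(J,I)=\Hom_{\A(K)}(H_{J\cup K},H_{I\cup K})$.
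\end{cor}

\begin{proof}
One inclusion is Lemma~\ref{lem:commute}.
If $x$ is $\A(K)$-linear and $v,w\in\cC(J,I)$, then $w^*x\in\A(J)$ by Proposition~\ref{prop:duality}, so $vw^*x\in\cC(J,I)$.
The elements $vw^*$ span an ideal of $\A(I)$, which acts nondegenerately by Corollary~\ref{cor:dense}.
Its ultraweak closure therefore contains~$1$, and $x\in\cC(J,I)$.
\end{proof}

\subsection{Fusion}

The reflection of $J\cup\bar J$ reverses orientation.
By (Z1) it induces an antiunitary involution $\Theta$ of $H_{J\cup\bar J}$.
Conjugation by $\Theta$ takes a local operator of $J$ to its mirror image, which is a local operator of~$\bar J$.
So $a\mapsto\Theta a^*\Theta$ is an isomorphism $\A(J)^\op\cong\A(\bar J)$.

\begin{prop}\label{prop:standard}
There is a canonical unitary of $\A(J)$-bimodules $L^2\A(J)\cong H_{J\cup\bar J}$.
It takes the modular conjugation to~$\Theta$.
\end{prop}

\begin{proof}
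Let $X$ be the surface with boundary $J\cup\bar J$ that consists of a disk for each interval of $J$ and a cylinder for each circle of~$J$.
Extend the reflection to $X$ so that its fixed set divides $X$ into two halves.
Choose an invariant metric that is a product near the boundary, and put $\Psi=Z(X)$.
Then $\Theta\Psi=\Psi$.
Local operators of $J$ can add an incoming circle to each component of~$X$, so $\Psi$ is cyclic for $\A(J)$ by Proposition~\ref{prop:rs}.
It is then cyclic for $\Theta\A(J)\Theta=\A(J)'$ as well.

The reflection divides the closed surface $X\cup\bar X$ into a half $D$ containing $J$ and its mirror image~$\bar D$.
Let $a$ and $b$ be monomials of~$J$.
Carry out the construction of Lemma~\ref{lem:insert} for $a$ in~$D$, and the mirror image of the construction for $b$ in~$\bar D$.
They take place in disjoint open sets, so they can be performed together, and they give
$$\langle\Psi,a\,\Theta b\Theta\,\Psi\rangle=\langle v_b,v_a\rangle_{H_{\partial D}}.$$
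Consequently $\langle\Psi,a\Theta a\Theta\Psi\rangle\ge0$ for all linear combinations $a$ of monomials, and by the Kaplansky density theorem for all $a\in\A(J)$.
By~(V3), $\Theta$ is the modular conjugation of~$\Psi$.
Thus $\Psi$ determines a unitary as claimed, under which $\Psi$ lies in the positive cone.

It remains to check independence of the choices.
The algebra $\A(J)$ is a factor, since $\A(J)$ and $\A(\bar J)$ generate $\B(H_{J\cup\bar J})$ by Corollary~\ref{cor:additive}.
So the unitaries obtained from two choices $X_1$ and $X_2$ differ by a scalar, which is a sign because both respect the conjugations.
After an invariant rescaling of the metric, $X_1\cup\bar X_2$ is a closed Riemannian surface, and it is the double of one of its halves under the reflection.
Hence $\langle Z(X_2),Z(X_1)\rangle\ge0$.
Cyclic vectors in the positive cone have strictly positive inner product, so the sign is~$+$.
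\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The algebras and their actions are given by Corollary~\ref{cor:transport}.
Parts (2) and (3) are Corollaries \ref{cor:split} and~\ref{cor:additive}.
Part~(1) is Proposition~\ref{prop:duality}, together with the fact that $\A(I)$ and $\A(K)$ generate $\A(Y)=\B(H_Y)$.

The first two claims of~(4) were just proved.
For the last, Proposition~\ref{prop:standard} and Corollary~\ref{cor:hom} identify the right $\A(J)$-linear maps $L^2\A(J)\to H_{I\cup\bar J}$ with $\cC(J,I)$.
By~(V4), the fusion $H_{I\cup\bar J}\boxtimes_{\A(J)}H_{J\cup K}$ is the completion of $\cC(J,I)\otimes H_{J\cup K}$ for the inner product
$$\langle x\otimes\xi,y\otimes\eta\rangle=\langle\xi,(x^*y)_K\,\eta\rangle=\langle x_K\xi,y_K\eta\rangle.$$
So $x\otimes\xi\mapsto x_K\xi$ is an isometry into $H_{I\cup K}$.
It is surjective by Corollary~\ref{cor:dense}.
It commutes with all local operators on the side of $I$ by construction, and with those on the side of $K$ by Lemma~\ref{lem:commute}.
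On a triple fusion, both ways of composing these unitaries send $x\otimes y\otimes\xi$ to $x_Ky_K\xi$, which proves associativity.
\end{proof}

\begin{rmk}\label{rmk:categories}
For a 0-manifold $P$ that bounds, the $P$-curves and the spaces $\cC(I,I')$ form a $W^*$-category, which is the value of the theory on~$P$.
In these terms, Theorem~\ref{thmA}(4) computes $H_{I\cup K}$ by pairing the objects determined by $I$ and~$K$.
The doubled theory $Y\mapsto H_{Y\sqcup\bar Y}$ receives such a category for every~$P$, because $P\sqcup\bar P$ always bounds.
We do not know whether the value of the original theory on two oppositely oriented points can always be factored, compatibly with gluing, into values on single points.
\end{rmk}

\subsection{Descent}

We now show that $\B(H)$ is the colimit of the algebras of arcs, as far as normal representations are concerned.
The argument adapts the relation between two-interval duality and sectors found by Kawahigashi, Longo and M\"uger~\cite{KLM}.

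\begin{thm}\label{thmC}
Let $\cK$ be a Hilbert space with unital normal representations $\pi_I$ of $\A(I)$ for all arcs $I\subset S^1$, compatible with inclusions.
Then there is a Hilbert space $\cK_0$ and a unitary $\cK\cong H\otimes\cK_0$ under which $\pi_I(x)=x\otimes1$ for all $I$ and~$x$.
\end{thm}

\begin{proof}
The algebras of arcs act irreducibly on~$H$.
By Zorn's lemma it suffices to find a nonzero intertwiner $H\to\cK$ when $\cK\ne0$.

Cut $S^1$ into consecutive arcs $I_1,K_1,I_2,K_2$, and put $L_j=K_1\cup I_j\cup K_2$.
Let $\cE_j$ be the space of bounded $\A(L_j)$-linear maps $H\to\cK$.
By~(V1), there is a nonzero $a\in\cE_1$, and there are $b_i\in\cE_2$ with $\sum_ib_ib_i^*=1$.
For $b\in\cE_2$, Theorem~\ref{thmA} gives
$$b^*b_i\in\A(L_2)'=\A(I_1),\qquad b^*a\in\A(K_1\sqcup K_2)'=\A(I_1)\vtimes\A(I_2).$$
Choose a normal functional $\omega$ on $\A(I_2)$ such that the slice map $E=\id\otimes\omega$ is nonzero on some~$b_i^*a$.
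As $E$ is normal and completely bounded,
$$t=\sum_ib_i\,E(b_i^*a)$$
is an element of~$\cE_2$.
As $E$ is an $\A(I_1)$-bimodule map, $b^*t=E(b^*a)$ for every $b\in\cE_2$.
In particular $t\ne0$.

The algebra $\A(L_2)$ is generated by $\A(K_1\cup I_2)$ and $\A(K_2)$, and each of these two arcs lies in a common arc with~$I_1$.
So the actions of $\A(I_1)$ and $\A(L_2)$ on $\cK$ commute.
For $x\in\A(I_1)$ and $b\in\cE_2$ it follows that $\pi_{I_1}(x)^*b\in\cE_2$, and therefore
$$b^*\pi_{I_1}(x)\,t=E\bigl(b^*\pi_{I_1}(x)\,a\bigr)=E(b^*a\,x)=b^*t\,x.$$
Thus $t$ intertwines $\A(I_1)$ as well as $\A(L_2)$.
Every arc can be cut into pieces that lie in $I_1$ or in~$L_2$, so $t$ is an intertwiner by Theorem~\ref{thmA}(3).
\end{proof}

\subsection{Unequal central charges}\label{sec:anomaly}

A \emph{projective} unitary conformal field theory is defined as in Definition~\ref{def:cft}, except that the unitaries and the vectors $Z(W)$ are given only up to phase.
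All identities are required up to phase, and (Z5) is required for some choice of phases.
This includes theories with central charges $c_L\ne c_R$, for which $c=(c_L+c_R)/2$.

\begin{thm}\label{thmD}
For a projective unitary conformal field theory, Theorem~\ref{thmB} holds up to phase, and Theorem~\ref{thmA}(1)--(3) and Theorem~\ref{thmC} hold as stated.
\end{thm}

\begin{proof}
Normalize the action of M\"obius transformations so that they fix~$\Omega$.
The arguments of Sections \ref{sec:cft} and~\ref{sec:touch} then apply with all identities read up to phase.
Lemmas \ref{lem:commute} and~\ref{lem:insert} hold up to phases that depend on the bordisms but not on the inserted vectors.
In the proof of Proposition~\ref{prop:point}, this multiplies $uU_t$ by a phase depending only on~$t$, which cancels in $U_t^*u^*uU_t$.
Proposition~\ref{prop:rs} and Corollary~\ref{cor:dense} are unaffected.
It remains to recover exact commutativity and the independence of $\A_K(I)$ from~$K$.

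Let $x\colon I\to I$ and $y\colon K\to K$ be monomials.
All their factors are trivial near some closed neighborhood $N$ of~$P$.
Since $P$ bounds, we can replace $N$ by a curve $N'$ that joins the ends of $I\setminus\Int N$ to one another, and the ends of $K\setminus\Int N$ to one another.
On the state space of the new closed 1-manifold, the monomials act by operators $x'$ and $y'$ on different tensor factors, so $x'y'=y'x'$.
For a local operator $v\colon N\to N'$ we have $vx=\alpha x'v$ and $vy=\beta y'v$ with phases $\alpha$,~$\beta$.
Hence $v(xy-yx)=0$, and Corollary~\ref{cor:dense} gives $xy=yx$.

Next, fix a local bordism $K\to K'$ as in Corollary~\ref{cor:dense}, and fix the phase of its operator for each $P$-curve.
For each local bordism $w$ between $P$-curves, choose the phase of $w_{K'}$ relative to that of $w_K$ so that the two commute exactly with this operator.
The proof of Corollary~\ref{cor:transport} then yields an isomorphism $\theta\colon\A_K(I)\to\A_{K'}(I)$ with $\theta(x)v=vx$ for the local operators $v$ of the fixed bordism.
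For any other monomial $v'\colon K\to K'$, the operator $v^*v'$ commutes with $x$ by the previous paragraph.
So $v^*(\theta(x)v'-v'x)=0$ for all~$v$, and hence $\theta(x)v'=v'x$.
This characterizes $\theta$ without reference to any choice, and shows that these isomorphisms are transitive and compatible with inclusions and diffeomorphisms.

The proofs of Proposition~\ref{prop:duality}, Corollaries \ref{cor:split} and~\ref{cor:additive}, and Theorem~\ref{thmC} now apply without change.
\end{proof}

\section{Von Neumann algebras}\label{sec:vn}

We record the standard facts used above; see Takesaki~\cite{Tak}.
Here $M$ and $N$ are von Neumann algebras.

\begin{enumerate}
\item[(V1)] The image of a normal $*$-homomorphism is ultraweakly closed.
Every normal $M$-module $\cK$ embeds in a direct sum of copies of any faithful normal module~$H$.
The adjoints of the components of such an embedding are $M$-linear maps $b_i\colon H\to\cK$ with $\sum_ib_ib_i^*=1$.

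\item[(V2)] $(M\vtimes N)'=M'\vtimes N'$.
For normal functionals $\omega$ on~$N$, the slice maps $\id\otimes\omega\colon M\vtimes N\to M$ are normal completely bounded $M$-bimodule maps, and they separate points.

\item[(V3)] A cyclic and separating vector $\Psi$ for $M\subset\B(H)$ identifies $H$ with the standard form~$L^2M$.
The vector $\Psi$ then lies in the positive cone, and $a\in M$ acts on the right by $\Theta a^*\Theta$, where $\Theta$ is the modular conjugation of~$\Psi$.
Vectors in the positive cone have nonnegative inner product, which vanishes only if their supports are orthogonal.

The following criterion goes back to Araki~\cite{Araki}.
An antiunitary involution $\Theta$ is the modular conjugation of $\Psi$ if $\Theta\Psi=\Psi$, $\Theta M\Theta=M'$, and $\langle\Psi,a\Theta a\Theta\Psi\rangle\ge0$ for all $a\in M$.
Indeed, let $S$ be the closure of $a\Psi\mapsto a^*\Psi$.
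The first two conditions give $\Theta S\Theta=S^*$, so $\Theta S$ is self-adjoint, and the third makes it positive.
Thus $S=\Theta\cdot\Theta S$ is the polar decomposition.

\item[(V4)] Let $H_1$ be a right and $H_2$ a left $M$-module.
For bounded right $M$-linear maps $x,y\colon L^2M\to H_1$ we have $x^*y\in M$.
The Connes fusion $H_1\boxtimes_MH_2$ is the Hausdorff completion of $\Hom_{M^\op}(L^2M,H_1)\otimes H_2$ for the form $\langle x\otimes\xi,y\otimes\eta\rangle=\langle\xi,x^*y\,\eta\rangle$.
\end{enumerate}

\end{document}
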